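# The rank governs $L^p$ wave growth on Iwasawa groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the distinguished Laplacian on the Iwasawa group of a noncompact symmetric space of rank $\ell$ and pseudo-dimension $\nu$. Wang, Yan and Zhang conjectured that the $L^p$ norm of its wave propagator grows with exponent $(\nu-1)|1/p-1/2|$. We prove this upper bound in every rank at the critical regularity, and show that the exponent is exact for $p=1$. For $1<p<\infty$ and smooth data, however, the exact exponent is $\ell\,|1/p-1/2|$. In rank one this halves the exponent of Müller, Thiele and Vallarino. The same method gives a Mihlin–Hörmander theorem with the sharp order $\ell/2$ at low frequency, and the boundedness of the Riesz transforms for all $1<p<\infty$ in every rank.

## 1. Introduction

Let $G=NAK$ be a connected noncompact semisimple Lie group with finite centre. Identify the *Iwasawa group* $S=NA$ with $X=G/K$. The distinguished Laplacian is $L=-\sum Y_j^2$, where $(Y_j)$ is an orthonormal left-invariant frame. The spaces $L^p=L^p(S)$ refer to right Haar measure. Put
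$$n=\dim S,\qquad \ell=\dim A,\qquad \nu=\ell+2|\Sigma_0^+|,\qquad \gamma=|1/p-1/2|,$$
where $\Sigma_0^+$ is the set of positive indivisible roots. For $SL(k,\mathbb R)$ one has $\ell=k-1$ and $\nu=k^2-1$. For Damek–Ricci spaces, $\ell=1$ and $\nu=3$. Write
$$U_\sigma(t)=(1+L)^{-\sigma/2}\cos(t\sqrt L).$$

### Previous results

*Waves.* Müller and Thiele [MT], on $ax+b$ groups, and Müller and Vallarino [MV], on Damek–Ricci spaces, proved $\|U_\sigma(t)\|_{p\to p}\lesssim t^{2\gamma}$ for $t\ge1$ and $\sigma>(n-1)\gamma$. The endpoint $\sigma=(n-1)\gamma$ is due to Wang and Yan [WY1] and to Wang, Yan and Zhang [WYZ]. See [AKRZ, WY2] for $p=1$. In higher rank, Kuznetsova and Song [KS] obtained $L^p$ growth bounds for smoothed propagators. The paper [WYZ] conjectures the exponent $(\nu-1)\gamma$ and asks for the estimate in higher rank at the sharp regularity.

*Multipliers.* In arbitrary rank, [CGHM, Si] treat multipliers with fixed, rather than scale-invariant, smoothness at the origin. In rank one, [HS, Va1] prove a Mihlin–Hörmander theorem of order $>3/2$ at zero and $>\max(3,n)/2$ at infinity. Vallarino [Va2] asks how far this theory extends to arbitrary rank. Hebisch [He] gives a Calderón–Zygmund decomposition valid in every rank.

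*Riesz transforms.* Calderón–Zygmund theory reaches only $p\le2$, because the adjoint kernels fail Hörmander's condition. The range $p>2$ was obtained by Martini [Ma] on $ax+b$ groups and by Liu and Martini [LM] on Damek–Ricci spaces.

### New results

**Theorem A.** *Let $S$ be an Iwasawa group and $t\ge1$.*

1. *There is $\sigma_*=\sigma_*(S)$ such that, for $\sigma\ge\sigma_*$ and $1<p<\infty$,*
$$\|U_\sigma(t)\|_{p\to p}\asymp t^{\ell\gamma}.$$
*If $\ell=1$, or if $S$ is any Damek–Ricci space, this holds for all $\sigma>(n-1)\gamma$.*
2. *For $\sigma>(n-1)/2$, one has $\|U_\sigma(t)\|_{1\to1}\asymp t^{(\nu-1)/2}$.*
3. *For $1<p<\infty$ and $\sigma=(n-1)\gamma$,*
$$\|U_\sigma(t)\|_{p\to p}\lesssim t^{(\nu-1)\gamma},\qquad \Big\|(1+L)^{\frac{1-\sigma}2}\frac{\sin t\sqrt L}{\sqrt L}\Big\|_{p\to p}\lesssim t^{\max(1,(\nu-1)\gamma)}.$$

Bounded times, and the necessity of $\sigma\ge(n-1)\gamma$, belong to the local theory [SSS].

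Multipliers are always extended evenly to $\mathbb R$. Fix an even $\beta\in C_c^\infty$, supported in $\frac12\le|\tau|\le2$, with $\sum_k\beta(2^{-k}\tau)=1$ for $\tau\neq0$.

**Theorem B.** *Let $S$ be an Iwasawa group, $s_0>\ell/2$ and $s_\infty>\max(n,\nu)/2$. For $1<p<\infty$,*
$$\|F(\sqrt L)\|_{p\to p}\lesssim\sup_{k\le0}\|\beta F(2^k\cdot)\|_{H^{s_0}}+\sup_{k>0}\|\beta F(2^k\cdot)\|_{H^{s_\infty}}.$$
*The number $\ell/2$ cannot be lowered.*

**Theorem C.** *On every Iwasawa group, the Riesz transforms $Y_jL^{-1/2}$ are bounded on $L^p$ for $1<p<\infty$.*

The main point is that $F(\sqrt L)$ is bounded on $L^p(N;L^2(A))$ as soon as $F$ is bounded and decays fast enough, with no smoothness assumption (Proposition 4.1). A wave can therefore grow in $L^p$ only by spreading in the $\ell$ directions of $A$. We deduce this from a formula for the spherical vector (Theorem 3.2), modelled on Casselman's $p$-adic formula [Ca]. Treating functions on $S$ as vector-valued functions on $N$ follows [Ma, LM].

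We do not determine the exact growth at $\sigma=(n-1)\gamma$, nor for $\sigma<\sigma_*$ when $\ell\ge2$. We do not claim that the condition on $s_\infty$ is optimal when $\nu>n$.

## 2. Kernel estimates

Identify $\mathfrak a$ with its dual and with $\mathbb R^\ell$. Let $m_\alpha$ be the root multiplicities, $\rho=\frac12\sum_{\alpha>0} m_\alpha\alpha$, and $W$ the Weyl group. Put $\lambda_\alpha=\langle\lambda,\alpha\rangle/|\alpha|^2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

Write points of $S$ as $ze^u$, with $z\in N$ and $u\in\mathfrak a$. Right Haar measure is $dz\,du$. The Riemannian measure, used in $\int_X$ and $L^2(X)$, is $e^{-2\rho(u)}dz\,du$. An element $H\in\mathfrak a$ acts as $\partial_H$. An element $Y\in\mathfrak g_\alpha$ acts as $e^{\alpha(u)}Y^N$, where $Y^N$ is left-invariant on $N$.

The following facts are standard [Hel, An, CGHM]. With $\mathcal D=(-\Delta_X-|\rho|^2)^{1/2}$, one has $L=e^{-\rho}\mathcal D^2e^{\rho}$. So the kernel of $F(\sqrt L)$ at $x=ze^u$, $x'=z'e^{u'}$ is $e^{-\rho(u+u')}\kappa_F(x'^{-1}x)$, where
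$$\kappa_F=c\int_{\mathfrak a} F(|\lambda|)\varphi_\lambda\frac{d\lambda}{|\mathbf c(\lambda)|^{2}},\qquad \|\kappa_F\|_{L^2(X)}^2=c\int_{\mathfrak a}|F(|\lambda|)|^2\frac{d\lambda}{|\mathbf c(\lambda)|^{2}}. \tag{2.1}$$
Here $\varphi_\lambda$ is the spherical function, and
$$|\mathbf c(\lambda)|^{-2}=\varpi(\lambda)^2\prod_{\alpha\in\Sigma_0^+}b_\alpha(\lambda_\alpha),\qquad \varpi(\lambda)=\prod_{\alpha\in\Sigma_0^+}\lambda_\alpha, \tag{2.2}$$
with $b_\alpha$ a positive even elliptic symbol of order $m_\alpha+m_{2\alpha}-2$. Thus the integral of $|\mathbf c|^{-2}$ over $|\lambda|=\Lambda$ is $O(v(\Lambda)/\Lambda)$, where $v(\Lambda)=\Lambda^\nu$ for $\Lambda\le1$ and $v(\Lambda)=\Lambda^n$ for $\Lambda\ge1$.

The $K$-average of $e^{\rho(u)}$ is $\varphi_0$. Hence, for $T=F(\sqrt L)$ and a left-invariant field $Y$,
$$\|T\|_{1\to1}=\int_X|\kappa_F|\varphi_0,\qquad \|YT\|_{1\to1}+\|TY\|_{1\to1}\lesssim\int_X(|\kappa_F|+|\nabla\kappa_F|)\varphi_0. \tag{2.3}$$

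In geodesic polar coordinates the Riemannian measure is $J\,dr\,d\omega$. At $ke^HK$, with $H\in\overline{\mathfrak a^+}$ and $r=|H|$,
$$J=r^{n-1}\prod_{\alpha>0}\Big(\frac{\sinh\alpha(H)}{\alpha(H)}\Big)^{m_\alpha},\qquad \varphi_0\asymp e^{-\rho(H)}\prod_{\alpha\in\Sigma_0^+}(1+\alpha(H)).$$
Since $d\omega=c\prod\alpha(\theta)^{m_\alpha}d\theta\,dk$ with $\theta=H/r$, for $r\ge\frac14$ we get
$$\int J\varphi_0^2\,d\omega\asymp r^{\nu-1},\qquad \int J^{1/2}\varphi_0\,d\omega\asymp r^{(\nu-1)/2}. \tag{2.4}$$

Say that $F$ has *type $R$* if $\operatorname{supp}\widehat F\subset[-R,R]$. By finite propagation speed, its kernel is then supported where $d(x,x')\le R$, and hence where $|u-u'|\le R$.

If $g\in H^s$ is even and supported in $[-2,2]$, a dyadic decomposition of $\widehat g$ gives
$$g=\sum_{j\ge0}g_j,\qquad g_j\text{ of type }2^j,\qquad \|\langle\tau\rangle^mg_j\|_2\lesssim_m2^{-js}\|g\|_{H^s}. \tag{2.5}$$
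Cauchy–Schwarz and (2.1)–(2.4) give, uniformly in $\Lambda>0$,
$$\|g_j(\sqrt L/\Lambda)\|_{1\to1}\lesssim2^{j(\max(n,\nu)/2-s)}\|g\|_{H^s}. \tag{2.6}$$

Let $\mathfrak h^1$ be $e^{-2\rho}$ times the local Hardy space of $X$ [Ta]. The next lemma follows the method of [CGHM, Si].

**Lemma 2.1.** *Suppose $F$ vanishes on $[-1,1]$ and $\sup_k\|\beta F(2^k\cdot)\|_{H^s}<\infty$ for some $s>\max(n,\nu)/2$. Then $F(\sqrt L)$ and $YL^{-1/2}F(\sqrt L)$ are bounded on $L^p$ for $1<p<\infty$, and from $\mathfrak h^1$ to $L^1$.*

*Proof.* Both operators are bounded on $L^2$. Decompose the part at frequency $2^k$, $k\ge0$, by (2.5). As in (2.6), the piece $(k,j)$ has norm $O(2^{-\epsilon j})$ on $L^1$ and on $L^\infty$. So the pieces with $j>k$ are summable.

A piece with $j\le k$ has kernel supported in $d\le2^{j-k}\le1$. By elliptic regularity, a derivative in either variable costs a factor $2^k$. Hörmander's integral for the sum of these pieces, at two points at distance $\delta$, is therefore at most
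$$C\sum_j2^{-\epsilon j}\sum_{k:\,2^{j-k}\ge\delta}\min(1,2^k\delta)\lesssim1$$
in either variable. Local Calderón–Zygmund theory applies. ∎

**Lemma 2.2.** *Let $a\in C_c^\infty(0,\infty)$, $\Lambda>0$ and $t\ge0$. Let $\kappa$ be the kernel of $a(\mathcal D/\Lambda)e^{\pm it\mathcal D}$, and put $\varrho=\langle\Lambda(r-t)\rangle$. For every $m$,*
$$\|\varrho^m\kappa\|_{L^2(X)}+(1+\Lambda)^{-1}\|\varrho^m\nabla\kappa\|_{L^2(X)}\lesssim v(\Lambda)^{1/2},$$
*uniformly for $a$ in a bounded subset of $C_c^\infty(0,\infty)$.*

*Proof.* For the first term it suffices, by (2.1), to bound the norm on $|r-t|>s$ by $C_m(\Lambda s)^{-m}v(\Lambda)^{1/2}$ when $\Lambda s\ge1$. The multiplier differs from a function of type $t+s$ by $O((\Lambda s)^{-m}\langle\tau/\Lambda\rangle^{-m})$. This settles the region $r>t+s$.

For the interior, take a $K$-invariant $h$ of norm one in $L^2(X)$, supported in $r\le t-s$. For a regular unit vector $\theta\in\mathfrak a$, put
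$$h_\theta(\tau)=\int_Xh\,\varphi_{\tau\theta},\qquad w_\theta(\tau)=|\tau|^{\ell-1}|\mathbf c(\tau\theta)|^{-2}.$$
Then
$$\int_X\kappa h=c\int d\theta\int_{\mathbb R}e^{\pm it\tau}a(\tau/\Lambda)w_\theta(\tau)h_\theta(\tau)\,d\tau,$$
where $a$ is extended by zero. By Harish-Chandra's integral formula, $h_\theta$ has type $t-s$.

By (2.2), $|(\tau\partial_\tau)^jw_\theta|\lesssim_jw_\theta$ uniformly in $\theta$. Hence $w_\theta(\Lambda)\le w_\theta(\tau)\max(|\tau|/\Lambda,\Lambda/|\tau|)^{2q}$ for a fixed integer $q$, and
$$a(\tau/\Lambda)w_\theta(\tau)=w_\theta(\Lambda)(\tau/\Lambda)^qa_\theta(\tau/\Lambda)$$
with $a_\theta$ bounded in $C_c^\infty$.

Since $\tau^qh_\theta$ also has type $t-s$, the frequencies of $a_\theta$ below $\Lambda s/2$ contribute nothing. Removing them smoothly leaves a function of size $O((\Lambda s)^{-m}\langle\cdot\rangle^{-m})$. The inner integral is thus at most
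$$C(\Lambda s)^{-m}(\Lambda w_\theta(\Lambda))^{1/2}\Big(\int|h_\theta|^2w_\theta\,d\tau\Big)^{1/2}.$$
Cauchy–Schwarz in $\theta$ and Plancherel's theorem give the claim.

For the gradient, integration by parts gives
$$\|\varrho^m\nabla\kappa\|^2\lesssim\|\varrho^m\kappa\|\,\|\varrho^m\Delta_X\kappa\|+\Lambda^2\|\varrho^m\kappa\|^2.$$
The first estimate controls the right side. ∎

For $t\ge1$, $\Lambda t\ge1$ and $m$ large, Cauchy–Schwarz and (2.4) give, for any $h$,
$$\int_X|h|\varphi_0\lesssim\Lambda^{-1/2}t^{(\nu-1)/2}\|\varrho^mh\|_{L^2(X)}. \tag{2.7}$$
Consequently
$$\|a(\sqrt L/\Lambda)e^{\pm it\sqrt L}\|_{1\to1}\lesssim(v(\Lambda)/\Lambda)^{1/2}\,t^{(\nu-1)/2}. \tag{2.8}$$

## 3. A formula for the spherical vector

Let $\bar P=MA\bar N$ be the opposite minimal parabolic subgroup. For $\lambda\in\mathfrak a$, let $I_\lambda$ consist of the functions on $G$ with $f|_K\in L^2$ and
$$f(gme^u\bar z)=e^{(\rho-i\lambda)(u)}f(g).$$
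The group $G$ acts unitarily by left translation $\pi$. Restriction to $N$ identifies $I_\lambda$ with $L^2(N)$.

A *family* is $f=(f_\lambda)$ with $f_\lambda\in I_\lambda$. Let $\mathbf 1$ be the family equal to $1$ on $K$. The normalized intertwining operators $I_\lambda\to I_{w\lambda}$ are unitary and define an action of $W$ on families. This action commutes with $\pi(G)$ and fixes $\mathbf 1$. It satisfies $w(pf)=(p\circ w^{-1})\,wf$ for scalar functions $p(\lambda)$.

For a simple root $\alpha$, let $G_\alpha=N_\alpha A_\alpha K_\alpha$ be the associated rank-one subgroup, and let $k_\alpha\in K_\alpha$ represent the reflection $s_\alpha$. Then $N=N^\alpha N_\alpha$, where $N^\alpha$ is built from the positive roots not proportional to $\alpha$ and is normalized by $G_\alpha$. Let $|x|$ be the standard homogeneous norm on $N_\alpha$, and put $Q=m_\alpha+2m_{2\alpha}$. We use three classical facts [Sch, Kn, JW].

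* **(I1)** For each $y\in N^\alpha$, $s_\alpha$ acts on the function $g\mapsto f_\lambda(yg)$, $g\in G_\alpha$, by the normalized intertwining operator of $G_\alpha$.
* **(I2)** On $N_\alpha$ this operator is a right convolution. Away from the origin its kernel is $c(\lambda_\alpha)|x|^{-Q-2i\lambda_\alpha}$, with $c$ of polynomial growth.
* **(I3)** On the sphere $K_\alpha/(M\cap K_\alpha)=N_\alpha\cup\{\infty\}$ it is diagonal on $K_\alpha$-types. Its eigenvalue on a type of degree $k$ is a product of $O(k)$ factors $\big(\frac{a-i\lambda_\alpha}{a+i\lambda_\alpha}\big)^{\pm1}$ with $a\ge\frac12$. In particular it is the identity when $\lambda_\alpha=0$.

Define the divided difference $\partial_\alpha=\lambda_\alpha^{-1}(1-s_\alpha)$. Using exponential coordinates, define two classes of families:

* $\mathcal S_m$: the function $f_\lambda(z)$ is $C^m$ on $\mathfrak a\times N$, and its derivatives of order $\le m$ are $O(\langle\lambda\rangle^C\langle z\rangle^{-m})$ for some $C$.
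* $\mathcal T^\alpha_m$: the function $f_\lambda(yk)$ is $C^m$ on $\mathfrak a\times N^\alpha\times K_\alpha$, and its derivatives of order $\le m$ are $O(\langle\lambda\rangle^C\langle y\rangle^{-m})$ for some $C$.

Given $m$, for $m'$ large enough,
$$\mathcal S_{m'}\subset\mathcal T^\alpha_m,\qquad \pi(k_\alpha)\mathcal T_m^\alpha=\mathcal T_m^\alpha,\qquad s_\alpha\mathcal T^\alpha_{m'}+\partial_\alpha\mathcal T^\alpha_{m'}\subset\mathcal T^\alpha_m. \tag{3.1}$$
For the first inclusion, one passes from $N_\alpha$ to the sphere by a birational change of variables and division by $\mathbf 1_\lambda|_{N_\alpha}$, which is a complex power of a positive polynomial. So decay of high order on $N_\alpha$ corresponds, in both directions, to vanishing of high order at $\infty$. The equality holds because $k_\alpha$ normalizes $N^\alpha$. The last inclusion follows from (I3) and Sobolev embedding: the $j$th derivative of an eigenvalue is $O(\langle k\rangle^j)$, and $f-s_\alpha f$ vanishes on $\lambda_\alpha=0$.

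**Lemma 3.1.** *For every $m$ there is $m'$ with $\mathcal T^\alpha_{m'}\subset\mathcal S_m+\partial_\alpha\mathcal S_m$.*

*Proof.* Write $\tau=\lambda_\alpha$, $s=s_\alpha$ and $H=\alpha/|\alpha|^2$. For $y\in N^\alpha$ and $g\in G_\alpha$, put
$$Df(yg)=\frac d{dt}\Big|_{t=0}f(ye^{-tH}g)-\frac Q2f(yg).$$
By (I1), $D$ commutes with $s$. Use the chart $\bar x\mapsto\bar xk_\alpha$, $\bar x\in\bar N_\alpha$, at $\infty$. There
$$f(ye^{-tH}\bar xk_\alpha)=e^{(Q/2-i\tau)t}f\big(y\,(e^{-tH}\bar xe^{tH})\,k_\alpha\big).$$
So $D$ multiplies a Taylor monomial of weighted degree $k$ by $k-i\tau$.

Fix a large $k_0$. For every real $\tau$, the polynomials $(\zeta-k)^2+\tau^2$, $0\le k\le k_0$, are pairwise coprime. Hence there is a unique polynomial $R(\tau^2,\zeta)$ of degree $\le2k_0+1$ in $\zeta$ with
$$R\equiv\frac{\zeta-k}{2i}\quad\bmod\ (\zeta-k)^2+\tau^2\qquad(0\le k\le k_0).$$
By Cramer's rule its coefficients are rational in $\tau^2$, with no poles for real $\tau$.

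Put $q_\pm=\pm\tau/2+R(\tau^2,D)$. Then $q_+-q_-=\tau$ and $sq_+=q_-s$. Therefore
$$q_+\partial_\alpha f+\partial_\alpha(q_+sf)=\tau^{-1}(q_+f-q_+sf+q_+sf-q_-f)=f.$$
Since $\tau/2+R(\tau^2,k-i\tau)=0$, the operator $q_+$ kills the Taylor expansion at $\infty$ up to weighted degree $k_0$. Take $k_0$ large, and then $m'$ large. By (3.1) and its proof, both $q_+\partial_\alpha f$ and $q_+sf$ lie in $\mathcal S_m$. ∎

Let $\operatorname{Alt}=\sum_{w\in W}\operatorname{sgn}(w)\,w$.

**Theorem 3.2.** *For every $m$ there is $\phi\in\mathcal S_m$ with $\varpi\mathbf 1=\operatorname{Alt}\phi$.*

The function $\mathbf 1_\lambda$ is not integrable on $N$. The theorem trades it for rapidly decaying functions and intertwining operators.

*Proof.* The space $G/\bar P$ is covered by the translates $k_wN\bar P/\bar P$, $w\in W$, where $k_w$ is a product of elements $k_\alpha$. A partition of unity gives
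$$\mathbf 1=\sum_w\pi(k_w)f_w,$$
with each $f_w$ compactly supported in $N$ and belonging to every $\mathcal S_m$.

By (3.1) and Lemma 3.1, $\pi(k_\alpha)\mathcal S_{m'}\subset\mathcal S_m+\partial_\alpha\mathcal S_m$ for $m'$ large. Also, $\pi(G)$ commutes with every $\partial_\alpha$. By induction on the length of $k_w$, the family $\mathbf 1$ is a finite sum of terms $\partial_{\alpha_1}\cdots\partial_{\alpha_j}f$ with $f\in\mathcal S_m$.

Expand $\partial_{\alpha_1}\cdots\partial_{\alpha_j}=\sum_wa_w(\lambda)w$. The $a_w$ are rational, with poles only on root hyperplanes. It is a standard property of divided differences that these poles are simple. Here is a proof.

The same operator maps polynomials to polynomials. Let $\lambda_0$ be a generic point of a root hyperplane $\alpha^\perp$, so that its stabilizer is $\{1,s_\alpha\}$. Choose a polynomial $p$ vanishing to high order on $W\lambda_0\setminus\{w^{-1}\lambda_0\}$, such that $p\circ w^{-1}$ agrees to high order at $\lambda_0$ with $1$, or with $\lambda_\alpha$. Apply the operator to $p$ and restrict to the line $\lambda_0+\mathbb R\alpha$. We find that $a_w+a_{s_\alpha w}$ and $\lambda_\alpha(a_w-a_{s_\alpha w})$ are regular at $\lambda_0$ on this line. So the pole of $a_w$ is at most simple.

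Thus each $\varpi a_w$ is a polynomial, and $\varpi\mathbf 1=\sum_ww\phi_w$ with $\phi_w\in\mathcal S_m$. Apply $\operatorname{Alt}$ and use $\operatorname{Alt}(\varpi\mathbf 1)=|W|\varpi\mathbf 1$. This gives the theorem with $\phi=|W|^{-1}\sum_w\operatorname{sgn}(w)\phi_w$. ∎

Define a representation of $S$ by $\tilde\pi(ze^u)=e^{-\rho(u)}\pi(ze^u)$. On $N$,
$$\tilde\pi(ze^u)f_\lambda(y)=e^{i\lambda(u)}f_\lambda^{[u]}(z^{-1}y),\qquad f^{[u]}(y)=e^{-2\rho(u)}f(e^{-u}ye^u). \tag{3.2}$$
The dilation $f\mapsto f^{[u]}$ preserves the $L^1(N)$ norm.

Call $\phi$ *admissible* if $|\partial_\lambda^j\phi_\lambda(z)|\lesssim\langle\lambda\rangle^C\Omega(z)$ for $|j|\le\ell+1$. Here $\Omega$ is a finite sum of functions of the form $\prod_i\langle t_i\rangle^{-1-\epsilon}$, each written in a system of coordinates $z=\prod_i\exp(t_iZ_i)$ with root vectors $Z_i$ and $dz=dt$. Families in $\mathcal S_m$ are admissible for large $m$.

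The next lemma is needed only for Theorem C.

**Lemma 3.3.** *For $Y\in\mathfrak n+\mathfrak a$, the family $\varpi\,d\tilde\pi(Y)\mathbf 1$ is a finite sum of terms $\operatorname{Alt}(l\psi)$, with $l$ a linear form in $\lambda$ and $\psi$ admissible.*

*Proof.* The family equals $\operatorname{Alt}(d\tilde\pi(Y)\phi)$, with $\phi$ from Theorem 3.2 and $m$ large. By (3.2),
$$d\tilde\pi(Y)\phi=l\phi+\operatorname{div}(\phi Z),$$
with $l$ linear and $Z$ a polynomial vector field on $N$. Expand $Z$ in left-invariant fields. Since the simple root spaces generate $\mathfrak n$, the divergence is a sum of terms $f=Y_\alpha^N\phi'$. Here $\alpha$ is simple, $Y_\alpha\in\mathfrak g_\alpha$, and $\phi'$ lies in a class $\mathcal S_{m}$ with $m$ as large as we wish.

Now $\operatorname{Alt}f=\frac12\operatorname{Alt}(\lambda_\alpha\partial_\alpha f)$, so it suffices to show that $\partial_\alpha f$ is admissible. The function $f$ has integral zero on each coset $yN_\alpha$. By (I2), $s_\alpha f(yx)=o(|x|^{-Q})$ as $x\to\infty$. Hence $\partial_\alpha f$, which is smooth on the sphere by (3.1), vanishes at $\infty$.

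The distance on the sphere from $x$ to $\infty$ is $O(|x|^{-1})$, and $|\partial_\lambda^j\mathbf 1_\lambda(x)|\lesssim(1+|x|)^{-Q}\log^{|j|}(2+|x|)$. Therefore
$$|\partial_\lambda^j(\partial_\alpha f)_\lambda(yx)|\lesssim\langle\lambda\rangle^C\langle y\rangle^{-m}(1+|x|)^{-Q-1/2}.$$
Since $Q$ is the homogeneous dimension of $N_\alpha$, the right side has a majorant of the required product form. ∎

## 4. The mixed-norm estimate

Fix one $\Omega$ serving all the admissible families above, and put
$$\mathcal Mf=\sup_{h\in\mathfrak a}|f|*\Omega^{[h]}.$$
The convolution is on $N$, and on functions of $(z,u)$ it acts in $z$ only. The operator $\mathcal M$ is dominated by a finite sum of compositions of one-dimensional Hardy–Littlewood operators along the fields $Z_i$. It therefore satisfies the Fefferman–Stein vector-valued inequalities for $1<p<\infty$.

Write $|f|_q(z)=\|f(z,\cdot)\|_{L^q(\mathfrak a)}$ and
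$$[F]_r=\|\langle\lambda\rangle^{C_0}F(|\lambda|)\|_{L^r(\mathfrak a)},$$
where $C_0=C_0(S)$ is sufficiently large.

**Proposition 4.1.** *Let $1<p<\infty$, $1\le q\le2$ and $1/r=1/q-1/2$. Then*
$$\sum_k|\langle F_k(\sqrt L)f_k,g_k\rangle|\lesssim\Big\|\Big(\sum_k[F_k]_r^2\,|\mathcal Mf_k|_q^2\Big)^{\frac12}\Big\|_{L^p(N)}\Big\|\Big(\sum_k|\mathcal Mg_k|_2^2\Big)^{\frac12}\Big\|_{L^{p'}(N)}.$$
*The same holds for $YF_k(\sqrt L)$ and $F_k(\sqrt L)Y$, with $[\,|\tau|F_k]_r$ in place of $[F_k]_r$.*

In particular, $F(\sqrt L)$ has norm $O([F]_\infty)$ on $L^p(N;L^2(\mathfrak a))$.

*Proof.* By approximation we may take finitely many test functions. For a family $\phi$, define the family
$$V_\phi f=\int f(z,u)\,\tilde\pi(ze^u)\phi\;dz\,du.$$
Spherical functions are the matrix coefficients of $\mathbf 1$. So (2.1) and (2.2) give
$$\langle F(\sqrt L)f,g\rangle=c\int_N\int_{\mathfrak a}F(|\lambda|)\,V_{\varpi\mathbf 1}f\;\overline{V_{\varpi\mathbf 1}g}\;\prod_\alpha b_\alpha(\lambda_\alpha)\,d\lambda\,dz. \tag{4.1}$$
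By Theorem 3.2, $V_{\varpi\mathbf 1}f=\operatorname{Alt}V_\phi f$ with $\phi$ admissible.

*Step 1: the intertwining operators.* By (I1) and (I2), $s_\alpha$ is a reflection in $\lambda$ composed with a convolution along $N_\alpha$ that is unitary for each $\lambda$. After multiplication by $\langle\lambda\rangle^{-C}$, its kernel is a Calderón–Zygmund kernel with values in the multiplication operators on $\mathcal H=\ell^2(L^2(d\lambda))$. Vector-valued Calderón–Zygmund theory on $N_\alpha$, followed by integration over $N^\alpha$, shows that $\langle\lambda\rangle^{-C}s_\alpha$ is bounded on $L^p(N;\mathcal H)$.

Radial functions of $\lambda$ commute with $W$. So $\langle\lambda\rangle^{-C}\operatorname{Alt}$ is bounded on $L^p(N;\mathcal H)$, for a larger $C$ independent of $p$.

*Step 2: admissible families.* For $C$ large, Fourier inversion in $\lambda$ gives
$$\langle\lambda\rangle^{-C}\phi_\lambda=\int_{\mathfrak a}e^{i\lambda(h)}\Phi_h\,dh,\qquad|\Phi_h|\lesssim\langle h\rangle^{-\ell-1}\Omega.$$
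By (3.2),
$$\langle\lambda\rangle^{-C}(V_\phi f)_\lambda(z)=\iint e^{i\lambda(u+h)}\big(f(\cdot,u)*\Phi_h^{[u]}\big)(z)\,du\,dh.$$
Minkowski's inequality in $h$ and the Hausdorff–Young inequality in $u$ bound the $L^{q'}(d\lambda)$ norm of this expression by $C|\mathcal Mf|_q(z)$. By Hölder's inequality, for any function $\mu(\lambda)$,
$$\|\mu\,V_\phi f(z)\|_{L^2(d\lambda)}\lesssim\|\langle\lambda\rangle^C\mu\|_r\,|\mathcal Mf|_q(z). \tag{4.2}$$

*Step 3: conclusion.* In (4.1), attach a large negative power of $\langle\lambda\rangle$ to the factor containing $g_k$. Attach $F_k$ and all remaining weights to the factor containing $f_k$. Use Cauchy–Schwarz in $(k,\lambda)$ and Hölder's inequality in $z$. Remove $\operatorname{Alt}$ by Step 1. Then apply (4.2), with exponent $q$ for $f_k$ and exponent $2$ for $g_k$.

Finally, $V_\phi(Yf)=-V_{d\tilde\pi(Y)\phi}f$. By Lemma 3.3, a derivative on either side contributes a factor $O(|\lambda|)$, which we attach to $F_k$. ∎

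**Corollary 4.2.** *Let $1<p<\infty$.*

(a) *If $F$ has type $R$, then $\|F(\sqrt L)\|_{p\to p}\lesssim R^{\ell\gamma}[F]_{1/\gamma}$.*

(b) *If $F_k$ has type $R_k$, then $(f_k)\mapsto(F_k(\sqrt L)f_k)$ has norm $O(\sup_kR_k^{\ell/2}[F_k]_2)$ on $L^p(\ell^2)$. The same holds for $YF_k(\sqrt L)$, with $[\,|\tau|F_k]_2$.*

*Proof.* By duality we may assume $p\le2$, provided we also treat $F_k(\sqrt L)Y$ in (b).

(a) Tile $\mathfrak a$ by cubes $I$ of side $R$. By finite propagation speed,
$$\langle F(\sqrt L)f,g\rangle=\sum_I\langle F(\sqrt L)(1_If),1_{3I}g\rangle.$$
Apply Proposition 4.1 with $q=p$ to each term. The operator $\mathcal M$ commutes with the cutoffs, and
$$|1_{3I}\mathcal Mg|_2\lesssim R^{\ell\gamma}|1_{3I}\mathcal Mg|_{p'}.$$
So each term is $O(R^{\ell\gamma}[F]_{1/\gamma}\|1_If\|_p\|1_{3I}g\|_{p'})$. Sum by Hölder's inequality.

(b) Let $T_k$ be any of the three operator families, and let $A$ be the corresponding supremum. Let $\chi_{k,h}(u)$ and $\chi'_{k,h}(u)$ be the indicators of $B(h,R_k)$ and $B(h,2R_k)$. Then
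$$\sum_k\langle T_kf_k,g_k\rangle=c\int_{\mathfrak a}\sum_k\big\langle T_k(R_k^{-\ell/2}\chi'_{k,h}f_k),\,R_k^{-\ell/2}\chi_{k,h}g_k\big\rangle\,dh.$$
For fixed $h$ use Proposition 4.1 with $q=1$. Then use Hölder's inequality in $h$. With $E_k$ denoting the average in $u$ over balls of radius $2R_k$, the result is at most
$$CA\,\Big\|\Big(\sum_k(E_k\mathcal Mf_k)^2\Big)^{\frac12}\Big\|_p\,\Big\|\Big(\sum_kE_k\big[(\mathcal Mg_k)^2\big]\Big)^{\frac12}\Big\|_{p'}.$$
The first norm is $O(\|(f_k)\|_{L^p(\ell^2)})$ by the Fefferman–Stein inequality. For the second, use $p'\ge2$. Pair the sum with a function in $L^{(p'/2)'}$, move $E_k$ onto that function, and apply the maximal theorem. This gives $O(\|(g_k)\|_{L^{p'}(\ell^2)})$. ∎

## 5. The exact growth for $1<p<\infty$

### 5.1 The upper bound

Put $\sigma_*=C_0+\ell$. An even symbol $\mu$ of order $-\sigma_*$ can be written as $\sum_{j\ge0}\mu_j$, where $\mu_j$ has type $2^j$ and $|\mu_j|\lesssim_m2^{-jm}\langle\tau\rangle^{-\sigma_*}$. The product $\mu_j(\tau)\cos t\tau$ has type $t+2^j$. Corollary 4.2(a) gives
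$$\|\mu(\sqrt L)\cos t\sqrt L\|_{p\to p}\lesssim t^{\ell\gamma}. \tag{5.1}$$
This is the upper bound in Theorem A(1) for $\sigma\ge\sigma_*$.

Similarly,
$$\Big\|\mu(\sqrt L)\frac{\sin t\sqrt L}{\sqrt L}\Big\|_{p\to p}\lesssim t^{\ell\gamma}\big\|\langle\lambda\rangle^{-\ell}\min(t,|\lambda|^{-1})\big\|_{1/\gamma}\lesssim t^{\max(1,(\nu-1)\gamma)}. \tag{5.2}$$
Indeed, the middle expression is $O(t^{\max(1,\ell\gamma)})$, up to a logarithm when $\ell\gamma=1$, and $\ell<\nu-1$.

### 5.2 The lower bound

**Proposition 5.1.** *Let $S$ be an Iwasawa group or a Damek–Ricci space. Let $\psi\in C_c^\infty$ be even and equal to $1$ on some interval. For $1<p<\infty$ and large $t$, the operator $T=\psi(\sqrt L)\cos t\sqrt L$ satisfies $\|T\|_{p\to p}\gtrsim t^{\ell\gamma}$.*

*Proof.* By duality assume $p\ge2$. We construct about $t$ waves that reflect at different heights and refocus at the same place.

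Fix a simple root $\alpha$. On a Damek–Ricci space, take the weight of the first layer. Write $u=(x,y)\in\mathbb R\times\mathbb R^{\ell-1}$ with $\alpha(u)=cx$, $c>0$, and correspondingly $\lambda=(\xi,\eta)$. Choose a unitary character $\chi_j$ of $N$ whose differential is supported on $\mathfrak g_\alpha$ and has norm $e^{-cj}$. Then
$$L(\chi_j(z)g(u))=\chi_j(z)\big(-\Delta_u+e^{2c(x-j)}\big)g(u).$$

For $\xi>0$, a multiple of the Bessel function $K_{i\xi/c}(e^{cx}/c)$ solves $-E''+e^{2cx}E=\xi^2E$ and has the form
$$E(\xi,x)=1_{x<0}\big(e^{i\xi x}+s(\xi)e^{-i\xi x}\big)+\varepsilon(\xi,x).$$
Here $s$ is smooth, and $|\partial_\xi^k\varepsilon|\lesssim_ke^{-c|x|}$ locally uniformly in $\xi$.

Fix $b\in C_c^\infty$ with $\int b=1$, supported where $\psi(|\lambda|)=1$ and $\xi>\frac45|\lambda|$. Put
$$\mathcal W_t[b](u)=\int e^{i\lambda(u)-it|\lambda|}b(\lambda)\,d\lambda,\qquad g_{j,t}(u)=\int e^{i\xi j+i\eta\cdot y-it|\lambda|}E(\xi,x-j)\,b(\lambda)\,d\lambda.$$
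Then
$$g_{j,t}=1_{x<j}\big(\mathcal W_t[b](x,y)+\mathcal W_t[sb](2j-x,y)\big)+\mathcal W_t[\varepsilon(\cdot,x-j)b](j,y). \tag{5.3}$$
Let $\Gamma$ be the cap of unit vectors with first coordinate $\ge\frac34$. Stationary phase gives
$$|\mathcal W_t[b](u)|\lesssim_mt^{-(\ell-1)/2}\langle\operatorname{dist}(u,t\Gamma)\rangle^{-m}\qquad(t\ge1).$$

Let $j$ range over the integers in $[t/4,t/2]$. The first and third terms of (5.3) are $O(t^{-m})$ in $L^p$. The second is concentrated near a reflected copy of $t\Gamma$, translated by $2j$ in the $x$ direction. Since $t\Gamma$ is a uniformly Lipschitz graph over $y$, the squares of these terms sum to $O(t^{-(\ell-1)}\langle u/t\rangle^{-m})$. Hence
$$\Big\|\Big(\sum_j|g_{j,t}|^2\Big)^{1/2}\Big\|_{L^p(\mathfrak a)}\lesssim t^{\ell/p-(\ell-1)/2}. \tag{5.4}$$

The operator $T$ has an integrable kernel, and it acts on bounded eigenfunctions of $L$ by its multiplier. This follows from uniqueness for the wave equation when the multiplier has finite type, and in general from (2.6). Thus
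$$T(\chi_jg_{j,t})=\chi_jh_j,\qquad h_j=\tfrac12(g_{j,0}+g_{j,2t}).$$
For $|u|\le1$, formula (5.3) gives $h_j=\frac12\mathcal W_0[b]+O(t^{-m})$. As $\mathcal W_0[b](0)=1$,
$$\Big\|\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\|_{L^p(\mathfrak a)}\gtrsim t^{1/2}. \tag{5.5}$$

Let $\zeta_R(z)$ be the indicator of a homogeneous ball of radius $R$ in $N$. These balls form a Følner family. So, for fixed $t$, dominated convergence gives
$$\|T(\zeta_R\chi_jg_{j,t})-\zeta_R\chi_jh_j\|_p=o(\|\zeta_R\|_{L^p(N)})\qquad(R\to\infty).$$
By the Marcinkiewicz–Zygmund theorem, $T$ has the same norm on $L^p(\ell^2)$ as on $L^p$. Dividing (5.5) by (5.4) yields $\|T\|_{p\to p}\gtrsim t^{\ell/2-\ell/p}$. ∎

The operator $\psi(\sqrt L)(1+L)^{\sigma/2}$ is bounded on $L^p$, so the lower bound in Theorem A(1) follows for large $t$. For bounded $t$, use $\|U_\sigma(t)\|_{p\to p}\ge\|U_\sigma(t)\|_{2\to2}=1$.

### 5.3 Damek–Ricci spaces

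Write $z=(V,Z)\in\mathfrak v\oplus\mathfrak z$, and put $Q=\frac12\dim\mathfrak v+\dim\mathfrak z$. Allowing $\mathfrak z=0$ includes every rank-one Iwasawa group, after rescaling the metric. The spherical analysis of [ADY] supplies the facts used for (2.6) and Lemma 2.2, with $\rho(u)=Qu/2$ and $\nu=3$. Both results therefore hold here.

The distance $d=d(ze^u,e^{u'})$ satisfies
$$4\cosh^2\tfrac d2=e^{-u-u'}B^2,\qquad B^2=\big(e^u+e^{u'}+\tfrac14|V|^2\big)^2+|Z|^2.$$
Thus $B\asymp e^u+e^{u'}+|z|^2$, where $|z|=(|V|^4+|Z|^2)^{1/4}$. The kernel of $F(\sqrt L)$ is $B^{-Q}h(d)$, with $h(r)=(2\cosh\frac r2)^Q\kappa_F(r)$.

We claim that, for $h$ supported in $[1,\infty)$ and any $R>0$,
$$\int_{\mathbb R}\int_{|z|\asymp R}B^{-Q}|h(d)|\,dz\,du\lesssim\|h\|_{L^1(\mathbb R)}. \tag{5.6}$$
Differentiating the distance formula gives
$$\tanh(d/2)\,\partial_ud=-1+2e^u\big(e^u+e^{u'}+\tfrac14|V|^2\big)B^{-2}.$$
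So $|\partial_ud|\ge\frac12$ unless $e^u\asymp e^{u'}+R^2$. Outside that range, integrate first in $u$ and use $\int_{|z|\asymp R}|z|^{-2Q}dz\lesssim1$.

The remaining region has bounded diameter, and there $B^{-Q}dz\,du$ is comparable to Riemannian measure. Geodesic spheres meet such a region in bounded area, by the divergence theorem and $|\Delta_Xd|\lesssim1+1/d$. The coarea formula completes the proof of (5.6).

Let $T=a(\sqrt L/\Lambda)\cos t\sqrt L$, with $a\in C_c^\infty(0,\infty)$, $t\ge1$ and $\Lambda\ge1/t$. Put $A=(v(\Lambda)/\Lambda)^{1/2}$. We show that
$$\|T\|_{L^1(\mathbb R;H^1(N))\to L^1}\lesssim(t\Lambda)^{1/2}+A\log(2+\Lambda), \tag{5.7}$$
where $H^1(N)$ is the atomic Hardy space [FS]. By left invariance, it suffices to estimate $T(f\otimes\delta_{u'})$ for an atom $f$ on the unit ball of $N$, uniformly in $u'$. There are three regions.

* On $|z|\le C$, $|u-u'|\le2t$, use Cauchy–Schwarz. The trace inequality $\|g(\cdot,u')\|_2^2\le2\|g\|_2\|L^{1/2}g\|_2$ gives, by duality, $\|T(f\otimes\delta_{u'})\|_2\lesssim\Lambda^{1/2}$. The contribution is $O((t\Lambda)^{1/2})$.
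* On $|z|\le C$, $|u-u'|>2t$, we have $d>2t$. Lemma 2.2 gives $O(1)$.
* On $|z|>C$, first remove smoothly the part of the kernel in $d\le2$. By Lemma 2.2 this costs $O(A)$, and the remaining profile satisfies $\|h\|_1\lesssim A$ and $\|h'\|_1\lesssim(1+\Lambda)A$. Horizontal derivatives on $N$ of $\log B$, and of $d$ where $d\ge1$, are $O(1/|z|)$. By (5.6) and the cancellation of $f$, the shell $|z|\asymp R$ contributes $O(A\min(1,(1+\Lambda)/R))$. The sum over dyadic $R$ is $O(A\log(2+\Lambda))$.

This proves (5.7). Complex interpolation with $L^2$, and duality, bound $\|T\|_{p\to p}$ by the power $2\gamma$ of its right side. That is $O((t\Lambda)^\gamma)$ for $\Lambda\le1$, and $O(t^\gamma\Lambda^{(n-1)\gamma}\log(2+\Lambda))$ for $\Lambda\ge1$.

Frequencies below $1/t$ contribute $O(1)$ by (2.6). For $p\ne2$, summing over dyadic $\Lambda$ gives $\|U_\sigma(t)\|_{p\to p}\lesssim t^\gamma$ when $\sigma>(n-1)\gamma$. The case $p=2$ is trivial. Theorem A(1) is proved.

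## 6. Critical regularity and $p=1$

Put $\vartheta=(n-1)\pi/4$. Let $\zeta(r)$ be smooth, equal to $0$ for $r\le\frac14$ and to $1$ for $r\ge\frac12$. The next lemma says that geometric optics is accurate uniformly in time.

**Lemma 6.1.** *Let $a\in C_c^\infty(0,\infty)$ and $\Lambda,t\ge1$. The kernel of $a(\mathcal D/\Lambda)e^{i(t\mathcal D-\vartheta)}$ is $\kappa=P+E$, where*
$$P=\zeta J^{-1/2}\Psi(t-r),\qquad \Psi(s)=(2\pi)^{-\frac{n+1}2}\int_0^\infty e^{i\tau s}\tau^{\frac{n-1}2}a(\tau/\Lambda)\,d\tau,$$
*and*
$$\int_X(|E|+\Lambda^{-1}|\nabla E|)\varphi_0\lesssim\Lambda^{\frac{n-1}2-\frac1{12}}\,t^{\frac{\nu-1}2}.$$

*Proof.* All norms are in $L^2(X)$. Put $\mathcal E(w)=\|\partial_tw\|+\|\mathcal Dw\|$, and recall that $\|\nabla w\|^2=\|\mathcal Dw\|^2+|\rho|^2\|w\|^2$.

The space $X$ has no conjugate points. At $t=1$, the function $P$ is the leading term of the Hadamard parametrix [Hö, §17.4], and the remainder is one order lower. So $\mathcal E(E)\lesssim\Lambda^{n/2}$ at $t=1$.

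Let $\eta=\Lambda^{-1/3}$. Choose a cutoff $\chi(\theta)$, $\theta=H/r$, with $j$th derivatives $O(\eta^{-j})$. Require that it vanish where $\min_{\alpha>0}\alpha(\theta)\le c\eta$ and equal $1$ where $\min_{\alpha>0}\alpha(\theta)\ge2c\eta$, for a small $c$. The support of $1-\chi$ has angular measure $O(\eta)$, and $|\nabla\log J|\lesssim1$ for $r\ge\frac14$. Hence, for all $t\ge1$,
$$\mathcal E((1-\chi)P)\lesssim(\eta^{1/2}\Lambda+\eta^{-1})\Lambda^{n/2}\lesssim\Lambda^{n/2+5/6}.$$

Put $\delta=\prod_{\alpha>0}(\sinh\alpha)^{m_\alpha}$. On $K$-invariant functions, $\delta^{1/2}\mathcal D^2\delta^{-1/2}=-\Delta_{\mathfrak a}+q$, where
$$q=\Big|\frac12\sum_{\alpha>0}m_\alpha\coth\alpha(H)\,\alpha\Big|^2-|\rho|^2-\frac12\sum_{\alpha>0}\frac{m_\alpha|\alpha|^2}{\sinh^2\alpha(H)}.$$
On the support of $\chi$ we have $q=O((\eta r)^{-2})$. Moreover,
$$\delta^{1/2}\chi P=r^{-(\ell-1)/2}\zeta(r)\Psi(t-r)\,\chi(\theta)\prod_{\alpha>0}\alpha(\theta)^{m_\alpha/2}.$$
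Apply $\partial_t^2-\Delta_{\mathfrak a}+q$ in polar coordinates. The terms with $\Psi''$ and $\Psi'$ cancel, apart from a negligible term containing $\zeta'$. What remains is $O((\eta r)^{-2})$ times $\delta^{1/2}J^{-1/2}|\Psi(t-r)|$, on $r\ge\frac14$. Thus
$$\|(\partial_t^2+\mathcal D^2)(\chi P)\|\lesssim\eta^{-2}t^{-2}\Lambda^{n/2}.$$

This is integrable in $t$. The energy inequality for $\kappa-\chi P$ now gives $\mathcal E(E)\lesssim\Lambda^{n/2+5/6}$ for all $t\ge1$.

Differentiation in $t$ replaces $a(\tau)$ by $i\Lambda\tau a(\tau)$ in both $\kappa$ and $P$. Applying the last bound also to $a(\tau)/\tau$, we obtain
$$\|E\|+\Lambda^{-1}\|\nabla E\|\lesssim\Lambda^{n/2-1/6}.$$
Both $\kappa$ and $P$ satisfy the weighted bounds of Lemma 2.2. Use $\|\varrho^mE\|^2\le\|E\|\,\|\varrho^{2m}E\|$, the same inequality for $\nabla E$, and (2.7). ∎

**Proof of Theorem A(2).** The upper bound follows by summing (2.8) over dyadic $\Lambda\ge1/t$, and using (2.6) for lower frequencies.

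For the lower bound take a real $a\neq0$. The kernel of $a(\mathcal D/\Lambda)\cos t\mathcal D$ is $\operatorname{Re}(e^{i\vartheta}\kappa)$. By Lemma 6.1 and (2.4), for large $\Lambda$,
$$\|a(\sqrt L/\Lambda)\cos t\sqrt L\|_{1\to1}\ge(c-C\Lambda^{-1/12})\,\Lambda^{\frac{n-1}2}t^{\frac{\nu-1}2}.$$
Fix one large $\Lambda$. The operator $a(\sqrt L/\Lambda)(1+L)^{\sigma/2}$ is bounded on $L^1$, and the claim follows. ∎

**Proof of Theorem A(3).** As in [Pe, WYZ], we factor the propagator into measures and operators of order zero. Let $\chi=\sum_{0\le k\le k_0}\beta(2^{-k}\cdot)$, and put
$$C_t=\chi(\sqrt L)L^{-\frac{n-1}4}\cos(t\sqrt L-\vartheta),\qquad S_t=\chi(\sqrt L)L^{-\frac{n+1}4}\sin(t\sqrt L-\vartheta).$$
Apply Lemma 6.1 to each dyadic piece. The errors for $C_t$ are summable, and so are the errors for $S_t$ together with their gradients. The main terms are $c\,\zeta J^{-1/2}g'(t-r)$ and $c\,\zeta J^{-1/2}g(t-r)$ respectively, where
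$$g(s)=\int_0^\infty\sin(\tau s)\chi(\tau)\frac{d\tau}\tau.$$

The sum defining $\chi$ telescopes, so $g'$ is the difference of two $L^1$-normalized dilates of a Schwartz function, at scales $\lesssim1$. Hence $g'$ and $g$ are bounded in $L^1(\langle s\rangle^mds)$, uniformly in $k_0$. By (2.3) and (2.4),
$$\|C_t\|_{1\to1}+\sum_j\|S_tY_j\|_{1\to1}\lesssim t^{(\nu-1)/2},$$
and we may let $k_0\to\infty$.

Let $\mu$ be an even symbol of order $0$ vanishing on $[-1,1]$. Since $L=-\sum Y_j^2$,
$$\mu(\sqrt L)L^{-\frac{n-1}4}e^{\pm i(t\sqrt L-\vartheta)}=C_t\,\mu(\sqrt L)\mp i\sum_j(S_tY_j)\big(Y_jL^{-1/2}\mu(\sqrt L)\big).$$
By Lemma 2.1, this operator maps $\mathfrak h^1$ to $L^1$ with norm $O(t^{(\nu-1)/2})$.

Now interpolate the analytic family $\mu(\sqrt L)L^{-(1-w)(n-1)/4}e^{\pm it\sqrt L}$ between this bound at $\operatorname{Re}w=0$ and the $L^2$ bound at $\operatorname{Re}w=1$. Conjugation by $e^{(2-w)\rho(u)}$ reduces this to interpolation with the local Hardy space of $X$ [Ta, MeV]. The factor $e^{is\rho(u)}$ multiplies that space with norm $O(1+|s|)$, so all bounds grow polynomially in $\operatorname{Im}w$. With duality, we obtain
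$$\|\mu(\sqrt L)L^{-(n-1)\gamma/2}e^{\pm it\sqrt L}\|_{p\to p}\lesssim t^{(\nu-1)\gamma}.$$
This handles the high frequencies of both propagators. Their low frequencies are covered by (5.1) and (5.2). ∎

**Remark.** The exponent $(\nu-1)\gamma$ is never optimal when $1<p<\infty$, $p\ne2$ and $\sigma>(n-1)\gamma$. By (2.8) and (5.1), the part of $U_\sigma(t)$ at frequency $\Lambda\ge1$ has norm at most
$$C\Lambda^{-\sigma}\min\big(\Lambda^{(n-1)\gamma}t^{(\nu-1)\gamma},\ \Lambda^{\sigma_*}t^{\ell\gamma}\big).$$
A geometric mean with small weight on the second bound is summable in $\Lambda$ and has a smaller power of $t$.

## 7. Multipliers and Riesz transforms

Let $g^{(k)}$, $k\le0$, be even functions supported in $[-2,2]$ and bounded in $H^s$, with $s>\ell/2$. Decompose them by (2.5). The function $F_k=g_j^{(k)}(2^{-k}\cdot)$ has type $R_k=2^{j-k}$, and
$$R_k^{\ell/2}\big([F_k]_2+2^{-k}[\,|\tau|F_k]_2\big)\lesssim2^{j(\ell/2-s)}.$$
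Summing Corollary 4.2(b) over $j$ shows that, for $1<p<\infty$,
$$\big(g^{(k)}(2^{-k}\sqrt L)\big)_{k\le0}\ \text{ and }\ \big(2^{-k}Yg^{(k)}(2^{-k}\sqrt L)\big)_{k\le0}\ \text{ are bounded on }L^p(\ell^2). \tag{7.1}$$

Put $\theta(\tau)=e^{-\tau^2}-e^{-4\tau^2}$ and $\Theta_k=\theta(2^{-k}\sqrt L)$. The sums $\sum\pm\Theta_k$ are multipliers of Laplace transform type for the symmetric Markov semigroup $e^{-tL}$. Stein's theorem [St] and Khintchine's inequality give
$$\|(\Theta_kf)\|_{L^p(\ell^2)}\lesssim\|f\|_p. \tag{7.2}$$

**Proof of Theorem B.** Lemma 2.1 handles the frequencies $2^k$ with $k>0$. The remaining part is
$$\sum_{k\le0}\Theta_k\,g^{(k)}(2^{-k}\sqrt L)\,\Theta_k,\qquad g^{(k)}=\beta F(2^k\cdot)/\theta^2.$$
It is bounded by (7.1), together with (7.2) for $p$ and $p'$.

For sharpness take $F(\tau)=\psi(\tau)\cos t\tau$, with $\psi$ as in Proposition 5.1 and supported in $\frac18\le|\tau|\le\frac12$. The right side of Theorem B is $O(t^{s_0})$. Hence $s_0\ge\ell\gamma$ for every $p$, that is, $s_0\ge\ell/2$. ∎

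**Proof of Theorem C.** By Lemma 2.1 it suffices to bound
$$\sum_{k\le0}T_k\Theta_k,\qquad T_k=2^{-k}Yg(2^{-k}\sqrt L),\qquad g=\frac{\beta}{|\tau|\theta}.$$
We combine (7.1) with a gain in $L^2$. The gain comes from a difference quotient argument in the style of Savaré [Sa].

Let $\mathcal Q(f)=\sum_j\|Y_jf\|_2^2$, with the frame adapted to the root spaces. For $h\in\mathfrak a^+$ put $f_h(z,u)=f(z,u+h)$. Then
$$\mathcal Q(f)-\mathcal Q(f_h)=\sum_{\alpha>0}\ \sum_{Y_j\in\mathfrak g_\alpha}(1-e^{-2\alpha(h)})\|Y_jf\|_2^2\ge0.$$
Suppose $f$ has spectrum in $\sqrt L\le2^{k+1}$. Expanding $\mathcal Q(f-f_h)$ gives
$$\mathcal Q(f-f_h)+\big(\mathcal Q(f)-\mathcal Q(f_h)\big)=2\operatorname{Re}\langle Lf,f-f_h\rangle\le2|h|\,\|Lf\|_2\|L^{1/2}f\|_2\lesssim|h|2^{3k}\|f\|_2^2. \tag{7.3}$$
Both terms on the left are nonnegative.

*The case $Y\in\mathfrak n$.* Fixing one $h$ in (7.3) gives $\|T_k\|_{2\to2}\lesssim2^{k/2}$. By (7.1), the $T_k$ are uniformly bounded on every $L^p$ with $1<p<\infty$. Interpolation gives $\|T_k\|_{p\to p}\lesssim2^{\epsilon(p)k}$, and the sum converges.

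*The case $Y\in\mathfrak a$.* Let $P_i$ be Euclidean Littlewood–Paley operators in $u$, at frequency $2^i$, with $\sum_iP_i^2=I$. Put
$$R_j=\sum_{k\le0}P_{k+j}^2T_k\Theta_k.$$
By (7.1), (7.2) and the Euclidean Littlewood–Paley inequality, the $R_j$ are uniformly bounded on every $L^p$ with $1<p<\infty$.

For $j\le0$ we have $\|P_{k+j}T_k\|_{2\to2}\lesssim2^j$, because $Y$ is a derivative in $u$. For $j>0$, average (7.3) over $h\in\mathfrak a^+$ with $|h|\le2^{-k-j}$. The average of $|e^{i\langle h,\xi\rangle}-1|^2$ is bounded below when $|\xi|\asymp2^{k+j}$. Plancherel's theorem in $u$ therefore gives $\|P_{k+j}T_k\|_{2\to2}\lesssim2^{-j/2}$.

By Cauchy–Schwarz in $k$, $\|R_j\|_{2\to2}\lesssim2^{-|j|/2}$. Interpolation shows that $\sum_jR_j$ converges in operator norm on $L^p$. ∎
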